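\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs, fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}

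\title{Strong approximation on affine Ch\^atelet surfaces over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integral points on the affine surfaces $x^2-ay^2=cP(t)$, where $P$ is separable of degree at most four. We prove unconditionally that, over every totally imaginary number field of degree at least $64$, the Brauer-Manin obstruction is the only obstruction to the integral Hasse principle and to strong approximation. Over an arbitrary totally imaginary field $k$, the same holds for $S$-integral points once $32$ places of $S$ split in $k(\sqrt a)$.

The proof removes the denominators of a rational point one prime at a time, by moving it along Pell conics. The required units come from a sieve argument which controls a $2$-Selmer group at the values of a binary quartic form, without finding prime values of the form.
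\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a number field with ring of integers $\OO$, and let $\cX$ be a separated $\OO$-scheme of finite type with smooth generic fibre $X$. It can happen that $\cX$ has points over every completion and none over $\OO$, so that the \textbf{integral Hasse principle} fails. Colliot-Th\'el\`ene and Xu \cite{CTX} showed that many such failures are explained by the \textbf{Brauer-Manin set} $X(\A_k)^{\Br}$, which Manin had introduced for rational points. They also showed that it explains all failures on large classes of homogeneous spaces. Outside that setting such converse statements are rare, because there are few ways to construct integral points.

A basic test case is the \textbf{affine Ch\^atelet surface}
\begin{equation}\label{X}
X\colon\quad x^2-ay^2=cP(t),
\end{equation}
where $a,c\in k^\times$, $a$ is not a square, and $P\in k[t]$ is monic, separable and nonconstant, of degree at most $4$. Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD} proved in 1987 that the Brauer-Manin obstruction controls the rational points of its smooth compactification. If $\deg P\le2$, then $X$ is a quadric. For $\deg P\ge3$, the question of the existence and density of integral points was raised by Colliot-Th\'el\`ene and Harari \cite{CTH}, who regarded it as beyond all known techniques.

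Berg \cite{Ber} studied the Brauer groups of these surfaces. She also showed that the obstruction does not account for the insolubility of $x^2+y^2+t^4=22$ over $\Z$ or $\Z[\frac12]$. In the positive direction, Gundlach \cite{Gun} and Mitankin \cite{Mit} treated certain families under Schinzel's hypothesis, and Browning, Sofos and Ter\"av\"ainen \cite{BST} proved an integral Hasse principle on average over $P$. Iyer \cite{Iye} and Grechuk and Agbanwa \cite{GA} constructed infinitely many integer solutions for special polynomials. We know of no number field over which the question has been answered for all quartic $P$. We prove the following.

\begin{theorem}\label{main}
Let $k$ be a totally imaginary number field and let $X$ be as in \eqref{X}. Let $S$ be a finite set of places containing the archimedean ones, and suppose that $a$ is a square in $k_v$ for at least $32$ places $v\in S$. Then $X(k)$ is dense in the projection of $X(\A_k)^{\Br}$ to $X(\A_k^S)$.
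\end{theorem}

Every complex place counts towards the $32$. We therefore obtain the integral analogue of the theorem of \cite{CTSSD}, with no condition on $a$, $c$ or the Galois group of $P$.

\begin{cor}\label{cor1}
Let $k$ be totally imaginary of degree at least $64$. For every affine Ch\^atelet surface over $k$, the Brauer-Manin obstruction is the only obstruction to strong approximation off the archimedean places. In particular, it is the only obstruction to the integral Hasse principle for every model over $\OO$.
\end{cor}

For a general quartic the obstruction disappears.

\begin{cor}\label{cor2}
Let $k$ be as in Corollary \ref{cor1}, let $a\in\OO$ be a nonsquare, and let $f\in\OO[t]$ be a quartic with Galois group $A_4$ or $S_4$. Then $x^2-ay^2=f(t)$ is soluble in $\OO$ if and only if it is soluble in $\OO_v$ for every finite place $v$.
\end{cor}

The number of places of $S$ at which $a$ is a square is the rank of the group of $S$-integral solutions of $x^2-ay^2=1$. In Berg's counterexamples this rank is $0$. We expect that rank $1$ suffices over any number field, but we do not prove this. In particular, our results do not cover the ring $\Z$, nor polynomials of degree greater than $4$.

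\subsection{Strategy and Outline}
In \S\ref{descent} we reduce Theorem \ref{main} to a statement about the coordinate $t$ alone. The class group of the fibres is handled with auxiliary places, in the spirit of Harari's fibration method \cite{Har}.

In \S\ref{conics} we construct pencils of Pell conics through a given rational point. Their discriminants are the values of a binary quartic form. The idea of splitting four singular fibres by a double cover of the line occurs in the work of Mestre \cite{Mes} and Swinnerton-Dyer \cite{SD}, and the tangent identity that we use is close to the one in \cite{GA}. We arrange that a local point of order $4$ on the Pell torus clears one prime from the denominator of $t$.

In \S\ref{units} we find a member of the pencil on which global units approximate that point. This amounts to the vanishing of a $2$-Selmer group. Harpaz \cite{Hpz} used such groups to study integral points, under Schinzel's hypothesis. In place of that hypothesis, we first make the Selmer group large, so that an unwanted divisor of the discriminant has to satisfy many congruences. We then remove the classes that we have introduced by means of primes of prescribed sizes. The first step uses primes of residue degree two, whose effect on $4$-ranks is known from \cite{FKP}. It is the essential use of the hypothesis that $k$ is totally imaginary.

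In \S\ref{denominators} we complete the proof, and in \S\ref{examples} we give examples.

\subsection{Terminology}
We identify finite places with prime ideals. We write $v(\cdot)$ for the normalized valuation, $\pi$ for a uniformizer, and $\N$ for the absolute norm. An element $t\in k$ has a \emph{pole} at $v$ if $v(t)<0$.

Put $L=k(\sqrt a)$ and $K=k[\tau]/(P)$, and let $\theta\in K$ be the class of $\tau$. Let $\Nm\colon K_L=K\otimes L\to K$ be the norm, and let $\cN=\Nm(K_L^\times)$. This group contains the squares. Define $\cN_v\subset K_v^\times$ in the same way, where $K_v=K\otimes k_v$.

A finite place $v$ is \emph{good} if it is odd, $\N v>200$, $a$ is a unit at $v$, and $P$ is integral at $v$ with separable reduction. When an element $\rho\in K^\times$ is under discussion, we also require $\rho$ to be a unit at $v$. At a good place, $\cN_v$ consists of the elements which have even valuation in each factor of $K_v$ where $a$ is not a square.

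For $d\ne0$ let $H_d$ be the torus $\alpha^2-d\beta^2=1$, and let $H_d(k_v)^c$ be the maximal compact subgroup of $H_d(k_v)$. For finite $v$,
\begin{equation}\label{compact}
(\alpha,\beta)\in H_d(k_v)^c\quad\Longrightarrow\quad 2\alpha\in\OO_v\ \text{ and }\ 4d\beta^2\in\OO_v.
\end{equation}
Thus $\alpha,\beta\in\OO_v$ if $v$ is odd and $v(d)\le1$.

\section{Descent}\label{descent}

In this section $k$ may be any number field, except in Proposition \ref{approx} and its application. We use the following results on rational points; see also \cite[Chapter 7]{Sko}.

\begin{theorem}[{\cite[\S\S7--8]{CTSSD}}]\label{ctssd}\hfill
\begin{enumerate}
\item The rational points of a smooth compactification of $X$ are dense in its Brauer-Manin set.
\item If $\deg P=4$ and $\rho\in K^\times$, the variety $u_1-\theta u_2=\rho\Nm(z)$, with $(u_1,u_2)\in\A^2$ and $z\in R_{K_L/k}\G_m$, satisfies the Hasse principle and weak approximation.
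\end{enumerate}
\end{theorem}

The varieties in (2) are stably birational to universal torsors over Ch\^atelet surfaces.

\subsection{Torsors}
For $\rho\in K^\times$, consider the affine variety
\[ W_\rho\colon\quad t-\theta=\rho\Nm(z),\qquad (t,z)\in\A^1\times R_{K_L/k}\A^1. \]
If $\eta\in L^\times$ satisfies $N_{L/k}(\eta)=cN_{K/k}(\rho)$, then $x+y\sqrt a=\eta N_{K_L/L}(z)$ defines a morphism $W_\rho\to X$. Put
\[ Q=\{(\rho,\eta):N_{K/k}(\rho)=N_{L/k}(\eta)\}\subset R_{K/k}\G_m\times R_{L/k}\G_m, \]
and let $G$ be the kernel of the surjection $(\Nm,N_{K_L/L})\colon R_{K_L/k}\G_m\to Q$. Over $L$, the group $G$ is the norm one torus of $K_L/L$.

\begin{lemma}\label{lift}
Every point of $X(\A_k)^{\Br}$ lifts to $W_\rho(\A_k)$ for some pair $(\rho,\eta)$ with $N_{L/k}(\eta)=cN_{K/k}(\rho)$.
\end{lemma}

\begin{proof}
By Theorem \ref{ctssd}(1) there is a point $(x_0,y_0,t_0)\in X(k)$ with $P(t_0)\ne0$. It gives one such pair, namely $(t_0-\theta,\,x_0+y_0\sqrt a)$. Over $\bar k$, after rescaling, the morphism $W_\rho\to X$ is described by
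\[ z_i'z_i''=t-e_i,\qquad x+y\sqrt a=\prod z_i',\qquad x-y\sqrt a=c\prod z_i'', \]
where the $e_i$ are the roots of $P$. At most one $t-e_i$ vanishes at any point, so this is a $G$-torsor over all of $X$. By Hilbert's Theorem 90, $Q(k)\to H^1(k,G)$ is onto, so every twist comes from another pair $(\rho,\eta)$. By the Poitou--Tate sequence, an adelic point orthogonal to the cup products of the torsor with $H^1(k,\widehat G)$ lifts to a twist. The lift is integral almost everywhere by Lang's theorem.
\end{proof}

\subsection{Reduction to the base}
The following is proved in \S\ref{denominators}.

\begin{prop}\label{approx}
Let $k$ and $S$ be as in Theorem \ref{main}, let $\rho\in K^\times$, and let $T\supset S$ be a finite set outside which all places are good. For each finite $v\in T$, let $t_v\in k_v$ satisfy $t_v-\theta\in\rho\cN_v$. Then there is $t\in\OO_T$ with $t-\theta\in\rho\cN$ which is arbitrarily close to $t_v$ for all $v\in T\setminus S$.
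\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{approx}]
By Lemma \ref{lift} it suffices to prove that $W=W_\rho$ satisfies strong approximation off $S$ when $W(\A_k)\ne\emptyset$. Let $T$ be large, and let $\mathcal V_v\subset W(k_v)$ be nonempty and open for $v\in T\setminus S$. We seek a rational point which lies in these sets and is integral outside $T$.

Since $W$ is smooth, for each finite $v\in T$ we can choose $(t_v,z_v)\in W(k_v)$ with $P(t_v)\ne0$, lying in $\mathcal V_v$ if $v\notin S$. The torus $R=\ker\Nm$ acts on $W$ by multiplying $z$. For $v\in T\setminus S$, choose a neighbourhood $\mathcal V_v'$ of $(t_v,z_v)$ and an open subgroup $U_v\subset R(k_v)$ with $U_v\mathcal V_v'\subset\mathcal V_v$. Put $U_v=R(k_v)$ for $v\in S$ and $U_v=R(\OO_v)$ for $v\notin T$. The group
\[ C=R(\A_k)\big/R(k)\textstyle\prod_vU_v \]
has finite order $h$, and $z\mapsto z/\bar z$ makes it a quotient of the id\`ele class group of $K_L$. By Chebotarev's theorem, $C$ is generated by the classes of primes $\mathfrak P_1,\dots,\mathfrak P_l$ of $K_L$ which have degree one over distinct places $v_1,\dots,v_l\notin T$. At $v_i$ the field $L$ splits, and $\mathfrak P_i$ determines a root $e_i\in\OO_{v_i}$ of $P$.

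Apply Proposition \ref{approx} to $T\cup\{v_1,\dots,v_l\}$, with $t_{v_i}=e_i+\pi^h$. We obtain $t\in\OO_T$ such that the fibre $W_t$ is a trivial $R$-torsor, $W_t(k_v)$ meets $\mathcal V_v'$ for $v\in T\setminus S$, and $v_i(t-e_i)=h$. For $v\notin T$ the integral element $(t-\theta)/\rho$ is a norm from an unramified algebra, so $W_t$ has an $\OO_v$-point. These local points give an adelic point of $W_t\cong R$, and hence a class in $C$.

At $v_i$ write $K_L\otimes k_{v_i}=K_{v_i}\times K_{v_i}$, with $\mathfrak P_i$ in the first factor. Let $\varpi\in K_{v_i}$ be $\pi$ at $e_i$ and $1$ elsewhere. The points
\[ \big(\varpi^j,\ \varpi^{-j}(t-\theta)/\rho\big),\qquad 0\le j\le h, \]
are all integral, and they change our class by the successive powers of the class of $\mathfrak P_i$. We can therefore make the class trivial. Then a translate of the adelic point by $\prod U_v$ is rational, as required.
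\end{proof}

\section{Pell conics through a rational point}\label{conics}

Throughout this section $\deg P=4$, and $t\in k$ satisfies $P(t)\ne0$.

\subsection{The parameter surface}
Let $\ell\colon K\to k$ be the coefficient of $\theta^3$ in the basis $1,\theta,\theta^2,\theta^3$. If $\ell(w^2)=0$, then $w^2=g(\theta)$ for a unique polynomial
\[ g(\tau)=g_0(\tau-t)^2+g_1(\tau-t)+g_2. \]
The $g_i$ are quadratic forms in $w$. Define $Z\subset\PP(K\oplus k)$, with coordinates $(w:b)$, by
\[ Z\colon\quad \ell(w^2)=0,\qquad b^2=ag_2. \]
Over $\bar k$ these equations read
\[ \sum\frac{w_i^2}{P'(e_i)}=0,\qquad b^2=aP(t)\sum\frac{w_i^2}{P'(e_i)(t-e_i)}. \]
The pencil has five distinct singular members, so $Z$ is a smooth del Pezzo surface of degree $4$. It contains the point $o=(\theta-t:0)$, where $g_0=1$ and $g_1=b=0$.

Put $\Delta=ag_0$. For $\alpha,\beta$ with $f=\alpha^2-\Delta\beta^2\ne0$, a direct expansion gives
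\begin{equation}\label{move}
\Nm\big(\alpha(\theta-t)+\beta(b+w\sqrt a)\big)=f\,(t-\theta)(t'-\theta),\qquad
t'=t+\frac{ag_1\beta^2-2b\alpha\beta}{f}.
\end{equation}
Thus a point $(\alpha,\beta)$ of $H_\Delta$ moves $t$ without changing the class of $t-\theta$ modulo norms. Replacing $(w,b,\beta)$ by $(uw,ub,\beta/u)$, for a scalar $u$, does not change $f$ or $t'$.

\subsection{A pencil of conics}
Let $r\ne t$ satisfy $P(r)\ne0$. Let $\Theta_r$ be the plane of elements $w=q(\theta)/(\theta-r)$, where
\[ q(\tau)=\sigma_0\Big(1+\frac{P'(r)}{2P(r)}(\tau-r)\Big)+\sigma_1(\tau-r)^2. \]
The polynomial $q^2-\sigma_0^2P/P(r)$ is divisible by $(\tau-r)^2$. Hence $\ell(w^2)=0$, and the quotient is $g$. So the points of $Z$ with $w\in\Theta_r$ form a smooth conic
\begin{equation}\label{gamma}
\Gamma_r\colon\quad q(t)^2-\frac{(t-r)^2}{a}\,b^2=\frac{P(t)}{P(r)}\,\sigma_0^2,\qquad\text{on which}\quad g_0=\sigma_1^2-\frac{\sigma_0^2}{P(r)}.
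\end{equation}

Conversely, take a point of $Z$ with $\ell(w)\ne0$ and put $r=\ell(\theta w)/\ell(w)$. Then $(\theta-r)w=q(\theta)$ with $\deg q\le2$, and $q^2-(\tau-r)^2g=\kappa P$ for a scalar $\kappa$. In particular
\begin{equation}\label{jet}
q(r)^2=\kappa P(r),\qquad 2q(r)q'(r)=\kappa P'(r).
\end{equation}
If $P(r)\ne0$, then $q(r)\ne0$ because $\ell(w)\ne0$, and so $w\in\Theta_r$. Thus $Z$ has a dense open subset $Z^\circ$, each point of which lies on a conic $\Gamma_r$ defined over the same field as the point.

Call $r\in k_v$ \emph{admissible} if $r\ne t$ and $(r-\theta)(t-\theta)\in k_v^\times\cN_v$. Call a point of $Z(k_v)$ admissible if it lies on $\Gamma_r$ for such an $r$.

\begin{lemma}\label{globalr}
Given admissible $r_v$ at finitely many places, there is $r\in k$ arbitrarily close to each $r_v$ such that $\Gamma_r\cong\PP^1_k$. If $\Gamma_{r_v}(k_v)$ meets a given open subset of $Z(k_v)$, we may require the same of $\Gamma_r(k_v)$.
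\end{lemma}

\begin{proof}
Apply Theorem \ref{ctssd}(2) with $\rho=t-\theta$, and put $r=u_1/u_2$. Then $(r-\theta)(t-\theta)\in k^\times\cN$. Taking norms to $k$ shows that $P(t)/P(r)$ is a norm from $L$, so $\Gamma_r(k)\ne\emptyset$. The last assertion follows from the implicit function theorem.
\end{proof}

\subsection{Local points}

\begin{lemma}\label{local}
Let $v$ be a finite place.
\begin{enumerate}
\item There are admissible points arbitrarily close to $o$.
\item Suppose that $v$ is good and $t-\theta\in u\cN_v$, where $u\in k_v^\times$ is not a norm from $L\otimes k_v$. Then there is an admissible point at which $g_0$ is not a square.
\item Suppose that $v$ is good, $v(t)<0$ and $t-\theta\in\cN_v$. Then there is an admissible point at which $-\Delta$ is a nonzero square and $t-g_1/g_0\in\OO_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every $r\ne t$ close to $t$ is admissible. Take $\sigma_0=1$ and $b=0$, and let $q(t)$ be the square root of $P(t)/P(r)$ near $-1$. As $r\to t$ we have $\sigma_1\to\infty$ and $w/\sigma_1\to\theta-t$.

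For (2) and (3), suppose first that $a$ is a square in $K_v$. Then $\cN_v=K_v^\times$, so the admissible points are dense in $Z(k_v)$. The required conditions are open, so any point satisfying them will do. For (2) take $g=a\tau^2$ and $b=at$; here $g_0=a$, which is not a square in $k_v$. For (3) take $g=a(b_0^2-\tau(\tau-t))$ and $b=ab_0$, with $b_0$ so large that $g(\theta)$ is a square. Then $\Delta=-a^2$ and $t-g_1/g_0=0$. From now on, assume that $a$ is not a square in $K_v$.

(2) Here $v$ is inert in $L$ and $v(u)$ is odd. The algebra $K_v$ has a factor of odd degree, and hence at least two. In each of them $t-\theta$ has odd valuation. This is impossible for integral $t$, so $v(t)<0$. Choose $r\in\OO_v$ with $P(r)$ a unit; it is admissible. Take $\sigma_0=1$, and choose $\sigma_1\in\OO_v$ such that $g_0=\sigma_1^2-1/P(r)$ is a nonsquare unit. Then $g\in\OO_v[\tau]$, so $g_2=g(t)$ has the square class of $g_0$. Hence $ag_2$ is a square, and we have the required point.

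(3) Now $v(t)$ is even, say $t=t_1\pi^{-2m}$ with $t_1$ a unit. Over the residue field, consider the curve
\[ w^2=at_1(\theta-t'),\qquad P(t')\ne0, \]
in the variables $w,t'$. It is a geometrically irreducible curve of genus $5$ with $40$ points removed. By Weil's bound it has a rational point. Lift $t'$ to $\OO_v$, and put
\[ g=-a\pi^{2m}(\tau-t)(\tau-t')\equiv at_1(\tau-t')\pmod\pi. \]
By Hensel's lemma $g(\theta)=w^2$ for a unit $w$. At $(w:0)\in Z(k_v)$ we have $-\Delta=a^2\pi^{2m}$ and $t-g_1/g_0=t'$.

Pass to a nearby point of $Z^\circ$, and let $r$ be its parameter. If $v(r)<0$, or if $P(r)$ is a unit, then $r$ is admissible. Otherwise $r$, $q$ and $\kappa$ are integral, and \eqref{jet} gives $q(r)\equiv0$ and then $\kappa\equiv0\pmod\pi$. This makes $g$ a square modulo $\pi$, which is impossible because its reduction has degree one.
\end{proof}

At the remaining places we have no control over $r$, and we use the next lemma.

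\begin{lemma}\label{unit}
Let $v$ be good, with $t\in\OO_v$ and $P(t)\in\OO_v^\times$. If $\Gamma_r(k_v)\ne\emptyset$, it contains a point with a representative for which $b,g_1\in\OO_v$ and $g_0\in\OO_v^\times$.
\end{lemma}

\begin{proof}
Let $\overline\Theta$ be the reduction of $\Theta_r\cap\OO_v[\theta]$. It is a plane in a reduced algebra. For a basis $w,w'$, write $w^2=h_1(\theta)$, $ww'=h_2(\theta)$ and $w'^2=h_3(\theta)$, with $\deg h_i\le2$. Then $h_1h_3-h_2^2=\kappa P$ for some $\kappa$ in the residue field.

If $\kappa\ne0$, the quadratic forms $g_0$ and $g_2$ on $\overline\Theta$ have determinants $\kappa$ and $\kappa P(t)$, so they are nondegenerate. Suppose that $\kappa=0$. We cannot have $h_2=uh_1$ with $u$ constant, since then $(w'-uw)^2=0$. So $(h_1,h_2,h_3)$ is a constant multiple of $(l^2,ll',l'^2)$, for independent polynomials $l,l'$ of degree at most one. Then $g_0$ and $g_2$ are nonzero and have no common nontrivial zero. In both cases $g_0$ is a nonzero form, and it vanishes at no nonzero vector of the radical of $g_2$.

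Take a point $(w:b)\in\Gamma_r(k_v)$ with $w$ primitive. If $w$ reduces into the radical of $g_2$, we are done. Otherwise the point reduces to a smooth point of the conic $b^2=ag_2$. That conic then has at least $\N v$ smooth rational points, and $g_0$ vanishes at no more than four of them. Lift one of the others by Hensel's lemma.
\end{proof}

\subsection{The Galois group of the discriminant}

\begin{lemma}\label{galois}
There is a finite set $\mathcal E\subset k$ with the following property. If $t\notin\mathcal E$, then for infinitely many places $v$ there is a nonempty open set of admissible $r\in k_v$ for which the zeros of $g_0$ on $\Gamma_r$ are two $k_v$-points and one quadratic point.
\end{lemma}

\begin{proof}
Let $D$ be the curve $\sigma^2P(r)=1$. Regarding $t$ as a variable, define functions on $\A^1\times D$ by
\[ x_\pm=1+\frac{P'(r)}{2P(r)}(t-r)\pm\sigma(t-r)^2,\qquad f_\pm=x_\pm^2-\frac{P(t)}{P(r)}. \]
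By \eqref{gamma}, the zeros of $g_0$ are given by $\sigma_0=1$, $\sigma_1=\pm\sigma$ and $(t-r)^2b^2=af_\pm$.

Let $e\in\bar k$ be a root of $P$. Put $u=r-e$ and $P(r)=uP_1(u)$, where $P_1=u^3+p_2u^2+p_1u+p_0$ and $p_0\ne0$. At $t=e$ we have
\[ 4P_1^2x_+x_-=(P_1-uP_1')^2-4u^3P_1=(p_2^2-4p_1)u^4-8p_0u^3-2p_0p_2u^2+p_0^2. \]
This polynomial is nonconstant, and $uP_1(u)\ne0$ at its roots. So there is a point with $t=e$, $r\ne e$, $x_+=0$ and $x_-\ne0$. At that point $f_+=0$, $\partial f_+/\partial t\ne0$ and $f_-\ne0$. Thus $f_+$ vanishes to order one along an irreducible curve through the point. The function $t$ is nonconstant on this curve, since $x_+$ does not vanish identically on $t=e$.

It follows that for all but finitely many $t$, the function $f_+$ has a simple zero $(r_1,\sigma_1)\in D(\bar k)$ with $r_1\ne t$ and $f_-(r_1,\sigma_1)\ne0$. Let $v$ split completely in a field containing $r_1$, $\sigma_1$, $\sqrt a$ and $\sqrt{f_-(r_1,\sigma_1)}$. There is a nonempty open set of $r\in k_v$ near $r_1$ for which $\sigma\in k_v$, $f_-$ is a square, and $f_+$ has odd valuation. These $r$ are admissible because $v$ splits in $L$.
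\end{proof}

\section{Units in a quartic family}\label{units}

In this section $k$ is totally imaginary of degree $n$. Let $\Delta\in\OO[s_1,s_2]$ be an irreducible quartic form, and let $E=k(\vartheta)$ with $\Delta(\vartheta,1)=0$. Assume that $E/k$ has exactly one quadratic subextension, $k(\sqrt{\xi_0})$.

\begin{theorem}\label{pell}
There is a finite set of places $T_\Delta$ with the following property. Let $S$ contain the archimedean places, let $T\supset S\cup T_\Delta$ be finite, and let $\fp\in T\setminus S$ be odd. For each finite $v\in T$, let $\Omega_v\subset\PP^1(k_v)$ be nonempty and open. Assume that:
\begin{enumerate}
\item[(a)] there are at least $32$ places $v\in S$ such that $v$ is complex or $\Delta$ takes square values on $\Omega_v$;
\item[(b)] at some odd $v_0\in T\setminus(S\cup\{\fp\})$, the valuation of $\xi_0$ is odd and that of $\Delta$ is even on $\Omega_{v_0}$.
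\end{enumerate}
Then there is $s\in\OO^2$, representing a point of every $\Omega_v$, such that $d=\Delta(s)$ satisfies $v(d)\le1$ for all $v\notin T$, and such that every element of $2$-power order in $H_d(k_\fp)$ lies in the closure of
\[ \{\varepsilon\in H_d(k):\ \varepsilon\in H_d(k_v)^c\text{ for all }v\notin S\cup\{\fp\}\}. \]
\end{theorem}

We put into $T_\Delta$ the primes dividing $2$, the leading coefficient of $\Delta$ or its discriminant, together with generators of the class group. For any other prime $q$, let $\nu(q)$ be the number of roots of $\Delta(x,1)$ modulo $q$. The proportion of $s$ modulo $q$ with $q\mid\Delta(s)$ is
\[ \gamma(q)=\frac{\nu(q)}{\N q}-\frac{\nu(q)-1}{\N q^2}. \]
By Mertens' theorem for $E$, we may put enough small primes into $T_\Delta$ to ensure that
\begin{equation}\label{dim}
\prod_{q\notin T_\Delta,\ y<\N q\le y'}(1-\gamma(q))^{-1}\le2\,\frac{\log y'}{\log y}\qquad(2\le y\le y').
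\end{equation}

Let $B$ be a parameter tending to infinity, and put $\lambda=\log\log B$. Implied constants, and constants denoted by $C$, may depend on all the data of Theorem \ref{pell}.

\subsection{Auxiliary primes}
Let $m_0$ be $8$ times the product of the rational primes below $T$, and put $m=\lceil2\log\lambda\rceil$. Let $\ell_1,\dots,\ell_m$ be the first $m$ rational primes which are unramified in the Galois closure of $E(\zeta_{m_0})/\Q$ and whose Frobenius class is that of complex conjugation. By Chebotarev's theorem $\ell_i\ll m^2$. Since $k$ has no real place, every prime of $k$ above $\ell_i$ has residue degree $2$. It also splits completely in $E$. Let $\Sigma$ be the union of $T$ and all these primes.

Since $\ell_i\equiv-1\pmod{m_0}$, the number $-\ell_i$ is a square at every place of $T$. It is also a square at every prime above $\ell_j$ for $j\ne i$, because all elements of $\mathbb F_{\ell_j}$ are squares in $\mathbb F_{\ell_j^2}$.

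For each finite $v\in\Sigma$ choose a primitive vector $s_v\in\OO_v^2$ and an exponent $e_v\ge1$ as follows. If $v\mid\ell_i$, use Hensel's lemma to arrange $\Delta(s_v)=-\ell_i$, and take $e_v=2$. If $v\in T$, arrange that every primitive $s$ congruent to a multiple of $s_v$ modulo $v^{e_v}$ lies in $\Omega_v$ and has $\Delta(s)/\Delta(s_v)\in k_v^{\times2}$. Let $\Lambda_0\subset\OO^2$ be the module of all $s$ which are congruent to a multiple of $s_v$ modulo $v^{e_v}$ for each $v$. Let $D$ be its index, and put $\fm=\prod v^{e_v}$. Then
\begin{equation}\label{cheap}
\log D\ll\log\N\fm\ll m\log m.
\end{equation}
In particular $D$ and $\N\fm$ are $(\log B)^{o(1)}$.

Fix a small cube $\mathcal R\subset(k\otimes\mathbb R)^2$ about $(0,1)$, on which $s_2$ is bounded away from zero at each archimedean place. Let $\mathscr S$ be the set of $s\in\Lambda_0\cap B^{1/2n}\mathcal R$ which are divisible by no prime of $\Sigma$. It is cut out by congruences modulo $\fm$. Let $B^*$ be its expected cardinality, that is, volume times density. Since $\sum\ell_i^{-2}$ is bounded, $B^*\asymp B/D$. For $s\in\mathscr S$ and $v\in\Sigma$, the square class $\delta_v$ of $\Delta(s)$ in $k_v$ does not depend on $s$.

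Call an ideal $\fd$ of $E$ \emph{simple} if it is a product of primes of degree one over distinct primes of $k$ outside $\Sigma$. Call $s\in\mathscr S$ \emph{regular} if $s_1\OO+s_2\OO=\OO$ and $v(\Delta(s))\le1$ for all $v\notin\Sigma$. In that case the part $\fn(s)$ of $(s_1-\vartheta s_2)$ prime to $\Sigma$ is simple. Its primes correspond bijectively to the primes $v\notin\Sigma$ dividing $\Delta(s)$, and $\N\fn(s)\ll B^2$.

\subsection{The Selmer group}
For $v\in\Sigma$ define $\cL_v\subset k_v^\times/k_v^{\times2}$ as follows. At $\fp$ it is the whole group. At $v\notin S\cup\{\fp\}$ with $\delta_v=1$, it is the group of unramified classes. In all other cases it is $\langle\delta_v\rangle$. Put $\cL=\bigoplus\cL_v$. By (a), $\dim\cL\le|\Sigma|-31$.

The space $\bigoplus_{v\in\Sigma}k_v^\times/k_v^{\times2}$ has dimension $2|\Sigma|$ over $\mathbb F_2$. By class field theory, $\mathcal U=\OO_\Sigma^\times/\OO_\Sigma^{\times2}$ embeds in it as its own orthogonal complement for the product of the Hilbert symbols. Put
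\[ \cA=\mathcal U\cap\cL,\qquad \cA'=\mathcal U\cap\cL^\perp=(\mathcal U+\cL)^\perp,\qquad M=\dim\cA. \]
The independent classes $-\ell_i$ lie in $\cA$, so $m\le M\ll m$ and $\lambda2^{-M}\to0$. Also
\[ \dim\cA'=M+|\Sigma|-\dim\cL\ge M+31. \]
The kernel of $k^\times/k^{\times2}\to E^\times/E^{\times2}$ is generated by $\xi_0$. So the image of $\cA'$ has dimension at least $M+30$. By (b), $\xi_0\notin\cL_{v_0}$, so $\cA$ injects.

Call an ideal $\fd$ of $E$ prime to $\Sigma$ \emph{neutral} if the quadratic residue symbol $(\xi'/\fd)$ is $1$ for all $\xi'\in\cA'$.

\begin{lemma}\label{criterion}
A regular $s$ satisfies the conclusion of Theorem \ref{pell} provided that:
\begin{enumerate}
\item each nontrivial $\xi\in\cA$ is a nonresidue modulo some prime factor of $\fn(s)$;
\item $\fn(s)$ is not a product of two neutral ideals different from $(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
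By (1), $d=\Delta(s)$ is not a square. Put $F=k(\sqrt d)$. Let $U_\fp\subset H_d(k_\fp)$ be any open subgroup. Put $U_v=H_d(k_v)$ for $v\in S$, and $U_v=H_d(k_v)^c$ at the other places. It suffices to show that the finite group $H_d(\A_k)/H_d(k)\prod U_v$ has odd order. Indeed, an element of $2$-power order supported at $\fp$ then lies in $H_d(k)\prod U_v$.

Let $\chi$ be a character of this group with $\chi^2=1$. Through $x\mapsto x/\bar x$, it is a character of the id\`ele class group $C_F$ which is trivial on $C_k$. As such it satisfies $\chi(x/\bar x)=\chi(x)^2\chi(x\bar x)^{-1}=1$. By Hilbert's Theorem 90 for $C_F$, we get $\chi=\psi\circ N_{F/k}$ for a character $\psi$ of $C_k$, and $\psi^2=\chi|_{C_k}=1$. So $\psi$ corresponds to some $\xi\in k^\times/k^{\times2}$.

Triviality on the groups $U_v$ gives the following conditions. For $v\in\Sigma$ we have $\xi\in\cL_v$. For $v\notin\Sigma$, we have $\xi\in\langle d\rangle$ locally if $v\mid d$, and $v(\xi)$ is even otherwise. The class $\xi d$ satisfies the same conditions.

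Write $\fn(s)=\fd_1\fd_2$, where $\fd_1$ and $\fd_2$ collect the primes at which $\xi$ and $\xi d$, respectively, have odd valuation. Hilbert reciprocity for $(\xi,\xi')$ and $(\xi d,\xi')$, with $\xi'\in\cA'$, shows that both ideals are neutral. By (2), after exchanging $\xi$ and $\xi d$ if necessary, $\fd_1=(1)$. Then $\xi\in\cA$, and $\xi$ is a square at every $v\notin\Sigma$ dividing $d$. By (1), $\xi$ is trivial, and so is $\chi$.
\end{proof}

\subsection{Lattice points}
If $\fd$ is simple, or is the square of a simple prime, put
\[ \Lambda(\fd)=\{s\in\OO^2:\fd\mid s_1-\vartheta s_2\}. \]
This is an $\OO$-module of index $\N\fd$.

\begin{lemma}\label{crude}
An $\OO$-submodule of $\OO^2$ of index $Y$ contains $O(1+B/Y)$ vectors $s\in B^{1/2n}\mathcal R$ with coprime coordinates.
\end{lemma}

\begin{proof}
If all such vectors are proportional over $k$, they differ by units which are bounded at every archimedean place, so there are $O(1)$ of them. Otherwise the module contains $2n$ vectors of length $O(B^{1/2n})$ which are independent over $\Z$. It then has $O(B/Y)$ points in the cube.
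\end{proof}

Let $\fd$ be simple, and let $\ff$ be a squarefree ideal of $k$ prime to $\Sigma$ and to $\fd$. Define $R(\fd,\ff)$ by
\[ \#\{s\in\mathscr S\cap\Lambda(\fd):\ff\mid\Delta(s)\}=B^*\frac{\gamma(\ff)}{\N\fd}+R(\fd,\ff), \]
where $\gamma$ is extended multiplicatively. The next estimate follows the method of Daniel \cite{Dan}.

\begin{lemma}\label{level}
For $Y\le B$ we have $\displaystyle\sum_{\N\fd\,\N\ff^2\le Y}|R(\fd,\ff)|\ll B\,(Y/B)^{1/2n}(\log B)^C$.
\end{lemma}

\begin{proof}
For $q\notin\Sigma$ we have
\[ 1_{q\mid\Delta(s)}=\sum_{\fq}1_{\Lambda(\fq)}(s)-(\nu(q)-1)1_{q\OO^2}(s), \]
where $\fq$ runs over the simple primes above $q$. So $R(\fd,\ff)$ is a combination of at most $5^{\omega(\ff)}$ lattice point errors, with coefficients at most $3^{\omega(\ff)}$ in absolute value. Each error belongs to a module $\Lambda\subset\Lambda(\fd)$ of index $Y'\le Y$, on which $\ff\mid\Delta$.

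The set $\mathscr S\cap\Lambda$ is the intersection of the cube with at most $\N\fm^2\le\log B$ cosets of $\fm\Lambda$. Put $X_0=B^{1/2n}$, and let $\nu_1\le\dots\le\nu_{2n}$ be the successive minima of $\Lambda$. Those of $\fm\Lambda$ are no smaller, so each coset contributes an error
\[ O\Big(\sum_{0\le j<2n}\frac{X_0^j}{\nu_1\cdots\nu_j}\Big). \]
As $\Lambda$ is an $\OO$-module, $\nu_1\asymp\nu_n\ll Y'^{1/2n}\ll\nu_{n+1}\asymp\nu_{2n}$. The error is therefore $\ll(X_0/\nu_1)^n(X_0/Y'^{1/2n})^{n-1}$.

A given $s\ne0$ is a shortest vector for modules of total weight at most $\tau(\N\Delta(s))^C$, where $\tau$ now denotes the divisor function. By the standard bound for divisor moments of polynomial values \cite{Lan}, this weight has mean $O((\log B)^C)$ on balls of radius $O(X_0)$ about $0$. The modules with index between $Y'$ and $2Y'$ thus contribute
\[ \ll X_0^{2n-1}Y'^{-(n-1)/2n}\log B\sum_{0<\|s\|\ll Y'^{1/2n}}\frac{\tau(\N\Delta(s))^C}{\|s\|^n}\ll X_0^{2n-1}Y'^{1/2n}(\log B)^C. \]
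Summing dyadically over $Y'$ proves the lemma.
\end{proof}

\subsection{Values with a prescribed factorization}
For $1\le i\le M$ put
\[ \mu_i=\min(2^{i/2},\lambda^{1/2}),\qquad z=z_0=B^{1/100},\qquad \log z_i=e^{-\mu_i}\log z_{i-1}. \]
Since $\sum\mu_i=o(\lambda)$, we have $\log z_M\ge(\log B)^{9/10}$. Since $e^{-\mu_i}<1/4$, we have $z_jz_{j+1}\cdots z_M\le z_j^2$. For $I\subset\{1,\dots,M\}$ write $\Pi_I=\prod_{i\in I}\mu_i$, and let $\Pi$ be the full product. Then $\log\Pi\gg m^2$. Hence, using \eqref{cheap},
\begin{equation}\label{weights}
\prod_{i}(1+1/\mu_i)<11.5,\qquad 2^MD=\Pi^{o(1)}.
\end{equation}

Let $\mathcal P_i$ be the set of primes of $E$ with $z_i<\N\fq\le z_{i-1}$. An ideal $\fd\ne(1)$ has \emph{type $I$} if $\fd=\fr\prod_{i\in I}\fq_i$, where $\fq_i\in\mathcal P_i$ and all prime factors of $\fr$ have norm greater than $z$.

For $\xi\in\mathcal U$, the conductor of $E(\sqrt\xi)/E$ has norm at most $\log B$. The Siegel--Walfisz theorem for $E$ \cite{Mts} therefore gives, for $z_M\le y\le y'$,
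\begin{equation}\label{SW}
\sum_{y<\N\fq\le y'}\frac{(\xi/\fq)}{\N\fq}=1_{\xi\in E^{\times2}}\log\frac{\log y'}{\log y}+O\big(\exp(-(\log B)^{1/3})\big).
\end{equation}
The same holds for the sum over simple primes.

\begin{lemma}\label{neutral}
Let $J\subset[1,B]$ be an interval of logarithmic length $H\ge1$. Suppose that $J\subset(z^2,B]$ or $H\ge\frac12\log B$. For large $B$, the neutral ideals of type $I$ with norm in $J$ satisfy
\[ \sum\frac1{\N\fd}\le2^{-M-16}\,\Pi_I\,\frac H{\log B}. \]
\end{lemma}

\begin{proof}
Detect neutrality by averaging over the image of $\cA'$ in $E^\times/E^{\times2}$, which has at least $2^{M+30}$ elements. For a nontrivial character, sum first over a prime factor of $\fd$ of largest norm. By \eqref{SW}, the result is $O(\Pi_I\exp(-(\log B)^{1/3}))$, which is negligible.

For the trivial character, consider first the terms with $\fr\ne(1)$. The sum over the largest prime is at most $(H+o(1))/\log z$. The sum over the rest of $\fr$ is at most
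\[ \prod_{z<\N\fq\le B}(1-1/\N\fq)^{-1}=100+o(1). \]
So these terms give at most $(10^4+o(1))\Pi_IH/\log B$. The terms with $\fr=(1)$ give at most $(1+o(1))\Pi_I$, and occur only if $H\ge\frac12\log B$. The total is less than $2^{14}\Pi_IH/\log B$, with room to absorb the other characters.
\end{proof}

Put $V(y)=\prod_{q\notin\Sigma,\,\N q\le y}(1-\gamma(q))$. Let $\fd$ be simple and of some type, and let $y\le z$. Let $\Phi(\fd,y)$ count the $s\in\mathscr S\cap\Lambda(\fd)$ such that every prime $q\notin\Sigma$ with $\N q\le y$ and $q\mid\Delta(s)$ lies below $\fd$.

We apply the fundamental lemma of the sieve \cite[Theorem 6.9]{FI}, whose proof holds verbatim for prime ideals ordered by norm. Under \eqref{dim}, at level $y^{18}$, it gives the expected main term with relative error at most $2^{10}e^{-9}<0.13$. Omitting the primes below $\fd$ changes $V(y)$ by a factor $1+o(1)$. Hence
\begin{equation}\label{sieve}
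\frac{B^*V(y)}{2\,\N\fd}-R_y(\fd)\le\Phi(\fd,y)\le\frac{2B^*V(y)}{\N\fd}+R_y(\fd),\qquad R_y(\fd)=\sum_{\N\ff\le y^{18}}|R(\fd,\ff)|.
\end{equation}

Put $\cM=B^*V(z)\Pi$. Then $\cM\gg B\Pi/(D\log B)$, so $B/\log B=o(\cM)$. Let $\mathscr F$ be the set of regular $s$ such that $\fn(s)=\fr\fq_1\cdots\fq_M$ has type $\{1,\dots,M\}$ and the characters $(\cdot/\fq_i)$ form a basis of the dual of $\cA$. Every $s\in\mathscr F$ satisfies condition (1) of Lemma \ref{criterion}.

\begin{lemma}\label{many}
For large $B$ we have $\#\mathscr F\ge\cM/8$.
\end{lemma}

\begin{proof}
Since $\cA$ injects into $E^\times/E^{\times2}$, \eqref{SW} shows that the simple primes of each $\mathcal P_i$ are equidistributed in the dual of $\cA$. So the sum of $1/\N(\fq_1\cdots\fq_M)$ over the tuples which form a basis is at least
\[ (1-o(1))\,\Pi\prod_{i\ge1}(1-2^{-i})>0.28\,\Pi. \]
Sum $\Phi(\fq_1\cdots\fq_M,z)$ over these tuples. By \eqref{sieve} and Lemma \ref{level} with $Y=z^{38}$, the result is at least $(0.14-o(1))\cM$.

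It remains to discard the $s$ which are not regular. If a counted $s$ has a common factor in its coordinates, then it is divisible by a prime of norm greater than $z_M$. There are $O(B/z_M)$ such $s$, and each is counted at most $4^M$ times. Any other $s$ is counted at most once. If it is not regular, it lies in $\Lambda(\fq^2)$ for a simple prime with $z_M<\N\fq\ll B$. By Lemma \ref{crude}, the number of these is
\[ \ll\sum_{z_M<\N\fq\ll B}(1+B/\N\fq^2)\ll B/\log B. \]
Both contributions are $o(\cM)$.
\end{proof}

\subsection{Excluding neutral divisors}
Theorem \ref{pell} follows from Lemmas \ref{criterion} and \ref{many} and the next lemma.

\begin{lemma}\label{few}
At most $(1/32+o(1))\cM$ elements of $\mathscr F$ fail condition (2) of Lemma \ref{criterion}.
\end{lemma}

\begin{proof}
Suppose that $\fn(s)=\fd\fd'$, with both factors neutral and $1<\N\fd\le\N\fd'$. Put $Y=B/\N\fd$. For integers $h\ge0$, define $y_h$ by $\log y_h=e^{-h-1}\log z$. Let $A$ be a large constant, and let $h_0\le\lambda$ be the largest $h$ with $y_h\ge(\log B)^A$. We distinguish three ranges of $Y$.

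\smallskip
\noindent\textbf{Case (1): $e^{-h-1}\log B<\log Y\le e^{-h}\log B$ with $0\le h\le h_0$.}
Put $y=y_h$, so that $Y>y^{100}$. Let $j=j(h)\ge1$ be the least index with $z_j\le y$, or $j=M$ if there is none. Let $I$ be the type of $\fd$, and let $\fe$ be the product of the primes of $\fd'$ of norm at most $y$. Thus $\fe$ contains $\fq_i$ for each $i>j$ outside $I$, may contain $\fq_j$ if $j\notin I$, and contains nothing else. In particular $\N\fe\le y^3$.

The vector $s$ is counted by $\Phi(\fd\fe,y)$. We sum the upper bound \eqref{sieve} over $I$, $\fd$ and $\fe$. Each ideal $\fd\fe$ arises at most $2^M$ times, and $\N(\fd\fe)y^{36}\le B/y^{61}$. By Lemma \ref{level}, the remainders total $O(B/\log^2B)$ if $A$ is large enough.

For the main terms, apply Lemma \ref{neutral} with $H=(e^{-h}-e^{-h-1})\log B$. By \eqref{dim},
\[ V(y)\frac{H}{\log B}\le2(e-1)V(z)<4V(z). \]
By \eqref{SW} and \eqref{weights},
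\[ \sum_I\Pi_I\sum_\fe\frac1{\N\fe}\le(1+o(1))\,(1+2\mu_j)\prod_{i<j}(1+\mu_i)\prod_{i>j}2\mu_i\le36\cdot2^{M-j}\Pi. \]
So the main terms for this $h$ total at most $288\cdot2^{-16-j}\cM<2^{-7-j}\cM$. A given $j<M$ occurs for at most $\mu_j+1$ values of $h$. Therefore
\[ \sum_{h\le h_0}2^{-j(h)}\le\sum_{j\ge1}(2^{j/2}+1)2^{-j}+(\lambda+1)2^{-M}<4. \]
This case contributes at most $(1/32+o(1))\cM$.

\smallskip
Outside Case (1) we have $Y\le y_{h_0}^{100}\le(\log B)^{300A}$.

\smallskip
\noindent\textbf{Case (2): $D\le Y\le(\log B)^{300A}$.}
The vector $s$ lies in $\Lambda_0\cap\Lambda(\fd)$, which has index $D\,\N\fd\le B$. By Lemma \ref{crude}, each $\fd$ accounts for $O(B^*/\N\fd)$ vectors. Apply Lemma \ref{neutral} with $H=300A\lambda$, and note that $\sum_I\Pi_I\ll\Pi$. The contribution is
\[ \ll B^*\,2^{-M}\Pi\,\frac{\lambda}{\log B}\ll\lambda2^{-M}\cM=o(\cM). \]

\noindent\textbf{Case (3): $Y<D$.}
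Now both $\fd$ and $\fd'$ have norm between $B/D$ and $O(BD)$. Their types are complementary, so one of them has a type $I$ with $\Pi_I\le\Pi^{1/2}$. Applying Chebyshev's bound to the largest prime factor, we find $O(BD\,\Pi_I/\log B)$ ideals of type $I$ in this range. By Lemma \ref{crude}, each accounts for $O(1)$ vectors of $\mathscr F$. The contribution is
\[ \ll\frac{2^MBD\,\Pi^{1/2}}{\log B}\ll2^MD^2\,\Pi^{-1/2}\cM, \]
which is $o(\cM)$ by \eqref{weights}.
\end{proof}

\section{Removing denominators}\label{denominators}

We now prove Proposition \ref{approx}. We may enlarge $T$ freely, since at a good place any $t_v\in\OO_v$ with $P(t_v)$ a unit satisfies the hypothesis. We may also move each $t_v$ slightly.

\subsection{Reduction to degree four}
Suppose that $\deg P<4$. Choose $e\in\OO$ with $P(e)\ne0$, and enlarge $T$ so that $P(e)$ is a unit outside $T$. We may assume that $t_v\ne e$ for all $v$. Choose a nonzero $\rho'\in\OO_T$ in the square class of $t_v-e$ at every finite $v\in T$. Add to $T$ the primes dividing $\rho'$, with $t_v=e+\rho'$ at each of them. The hypotheses of the proposition then hold for $P(\tau)(\tau-e)$ and $(\rho,\rho')\in(K\times k)^\times$, and its conclusion for these data implies the original one.

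So assume that $\deg P=4$. Let $I_v$ be the prescribed open neighbourhood of $t_v$, for $v\in T\setminus S$. We may assume that $T\ne S$, and that each $I_v$ avoids the roots of $P$ and the set $\mathcal E$ of Lemma \ref{galois}. Call $t\in k$ a \emph{solution} if $t-\theta\in\rho\cN$ and $t\in I_v$ for all $v\in T\setminus S$. We need a solution with no pole outside $T$.

\subsection{A rational solution}

\begin{lemma}\label{start}
A solution exists.
\end{lemma}

\begin{proof}
Apply Theorem \ref{ctssd}(2), approximating $(u_1,u_2)=(t_v,1)$ at the finite places of $T$. With $t=u_1/u_2$ and $u=1/u_2$, we obtain $t-\theta\in u\rho\cN$, where $t\in I_v$ for $v\in T\setminus S$ and $u$ is a square at all places of $T$. If $u$ is a norm from $L$, we are done.

Otherwise, $u$ fails to be a local norm at finitely many places, all of them good. By Lemmas \ref{local}(2) and \ref{globalr}, and weak approximation on $\Gamma_r$, there is a point of $Z(k)$ at which $g_0$ is a nonsquare at each of these places. Consider the smooth quadric
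\[ \alpha^2-\Delta\beta^2=u(x^2-ay^2). \]
Its discriminant is $g_0$ up to squares, so it has points at these places. At every other place it has a point with $\beta=0$ and $\alpha\ne0$. By the Hasse principle and weak approximation for quadrics, it has a rational point with $\beta/\alpha$ arbitrarily small at $T\setminus S$. In \eqref{move}, the element $f$ is then $u$ times a norm from $L$, and $t'$ is close to $t$. Hence $t'$ is a solution.
\end{proof}

\subsection{Removing one pole}

\begin{lemma}\label{step}
Let $t$ be a solution with a pole at $\fp\notin T$. There is a solution $t'$ whose poles outside $T$ are among those of $t$ and do not include $\fp$.
\end{lemma}

\begin{proof}
Let $T_1$ consist of $T$, the poles of $t$ and the zeros of $P(t)$. For each finite $v\in T_1$ we choose an open subset $Z_v\subset Z(k_v)$ containing an admissible point.
\begin{itemize}
\item At $\fp$, take the set on which $-\Delta$ is a nonzero square and $t-g_1/g_0\in\OO_\fp$. Lemma \ref{local}(3) applies.
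\item At $v\ne\fp$, take a small neighbourhood of $o$. Lemma \ref{local}(1) applies. On this neighbourhood $\Delta\in ak_v^{\times2}$. By \eqref{compact}, we may assume that for all $(\alpha,\beta)\in H_\Delta(k_v)^c$ the element $t'$ of \eqref{move} lies in $t+\OO_v$, and also in $I_v$ if $v\in T\setminus S$.
\end{itemize}

Choose two further distinct places $v_0,v_1\notin T_1$. Let $v_0$ split completely in $L$ and in the splitting field of $P$. There is an admissible $r_{v_0}$ with $v_0(P(r_{v_0}))=1$. Let $v_1$ and $r_{v_1}$ be given by Lemma \ref{galois}. By Lemma \ref{globalr} there is $r\in k$, close to $r_{v_0}$ and $r_{v_1}$, such that $\Gamma_r\cong\PP^1$ and $\Gamma_r(k_v)$ meets every $Z_v$.

Parametrize $\Gamma_r$ by binary quadratic forms $w(s)$ and $b(s)$. Scale them so that $b(s)$, $g_1(s)$ and the quartic form $\Delta(s)$ have coefficients in $\OO$. By \eqref{gamma}, the zeros of $\Delta$ fall into two pairs, according to the sign in $\sigma_1/\sigma_0=\pm P(r)^{-1/2}$. The Galois group preserves this partition. It exchanges the pairs, by the choice at $v_0$, and it contains a transposition, by the choice at $v_1$. It is therefore dihedral of order $8$. So $\Delta$ is irreducible, and the only quadratic subextension of its root field is $k(\sqrt{P(r)})$.

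Put $T_2=T_1\cup\{v_0\}\cup T_\Delta$. For finite $v\in T_1$, let $\Omega_v=\Gamma_r(k_v)\cap Z_v$. For $v\in T_2\setminus T_1$, let $\Omega_v$ be the nonempty open set of points described in Lemma \ref{unit}. Hypothesis (a) of Theorem \ref{pell} holds because $a$ is a square at $32$ places of $S$. Hypothesis (b) holds at $v_0$. Let $s$ and $d=\Delta(s)$ be given by that theorem, applied to $T_2$.

Since $-d$ is a square in $k_\fp$, the group $H_d(k_\fp)$ contains the element $(0,(-d)^{-1/2})$, of order $4$. For this element, \eqref{move} gives the value $t-g_1/g_0\in\OO_\fp$. By Theorem \ref{pell}, there is therefore $(\alpha,\beta)\in H_d(k)$, lying in $H_d(k_v)^c$ for all $v\notin S\cup\{\fp\}$, such that
\[ t'=t+ag_1(s)\beta^2-2b(s)\alpha\beta \]
is integral at $\fp$.

At $v\in T_1\setminus(S\cup\{\fp\})$, the choice of $Z_v$ gives $t'-t\in\OO_v$, and $t'\in I_v$ when $v\in T$. At $v\in T_2\setminus T_1$, rescale to the representative of Lemma \ref{unit}; then \eqref{compact} shows that $t'\in\OO_v$. At $v\notin T_2$ we have $v(d)\le1$, so \eqref{compact} again gives $t'\in\OO_v$. Finally $P(t')\ne0$, and \eqref{move} gives $t'-\theta\in(t-\theta)\cN=\rho\cN$.
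\end{proof}

Starting from Lemma \ref{start} and applying Lemma \ref{step} finitely many times, we obtain a solution in $\OO_T$. This proves Proposition \ref{approx}, and with it Theorem \ref{main} and Corollary \ref{cor1}.

\section{Examples}\label{examples}

\subsection{General quartics}

\begin{proof}[Proof of Corollary \ref{cor2}]
Write $f=cP$ with $P$ monic. By Corollary \ref{cor1} it suffices to show that $\Br X$ consists of constant classes. By \cite[\S2]{Ber}, the quotient of $\Br X$ by these classes is $H^1(k,J)$, where $J=\operatorname{Pic}X_{\bar k}$. Over $L$, the module $J$ is $\Z[K_L/L]/\Z$.

The Galois group of $P$ over $L$ contains $A_4$. So $K_L/L$ is a quartic field extension with no nontrivial abelian subextension. Hence $H^0(L,J)=0$ and
\[ H^1(L,J)=\ker\big(H^2(L,\Z)\to H^2(K_L,\Z)\big)=0. \]
The inflation-restriction sequence gives $H^1(k,J)=0$.
\end{proof}

\subsection{Two squares and a fourth power}

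\begin{prop}
Let $\cX$ be a model over $\Z$ of an affine Ch\^atelet surface, with nonempty integral Brauer-Manin set. Then $\cX(\OO)\ne\emptyset$ for the ring of integers $\OO$ of every totally imaginary field $k$ of degree at least $64$.
\end{prop}

\begin{proof}
By Lemma \ref{lift} over $\Q$, some $W_\rho$ has an adelic point whose image in $\cX$ is integral. This remains true over $k$. If $a$ is not a square in $k$, we showed in \S\ref{descent} that $W_\rho$ satisfies strong approximation over $k$ off the archimedean places. If $a$ is a square, the same argument applies with $L=k\times k$, since Proposition \ref{approx} is then strong approximation for $\A^1$. In either case some point of $W_\rho(k)$ has integral image.
\end{proof}

Berg \cite[\S5]{Ber} showed that the equations
\[ x^2+y^2+t^4=m,\qquad m=22,\ 43,\ 67,\ 70,\ 78,\ 93, \]
have nonempty integral Brauer-Manin set and no solution in $\Z$. By the proposition, each of them is soluble in the ring of integers of every totally imaginary field of degree at least $64$.

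\end{document}
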